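\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}{Algorithm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\ones}{\mathbf{1}}

\title{Global Active-Set Identification with Polynomially Many\\ Noisy Equality-Constrained Subproblems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Once its optimal active set is known, an inequality-constrained problem becomes an equality-constrained one. This paper asks how many equality-constrained problems must be solved to find that set. For a general convex objective in $n$ variables and $m$ linear inequality constraints, it is shown that $O(n^4\log m\,(\log m+\log\log(1/\delta)))$ subproblems suffice, where $\delta$ is any number such that the nonzero slacks of some solution lie in $[\delta,1/\delta]$. The guarantee is global. It involves no Lipschitz constant or condition number, and it requires no smoothness, second-order condition, linear independence, or strict complementarity. The method needs only the Lagrange multipliers of the subproblems, and these may carry adversarial relative errors of a fixed size that depends only on $n$ and $m$. When subproblems are solved exactly, a second method computes an exact solution with numbers of subproblems and of additional operations that are both polynomial in $m$ and $\log\log(1/\delta)$.
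\end{abstract}

\section{Introduction}

Active-set methods rest on the premise that equality constraints are easier to handle than inequality constraints. Such a method solves a sequence of equality-constrained subproblems and uses the results to discover which inequalities hold at equality at a solution. Two questions about this approach are basic. How many subproblems are needed, and how accurate must the information obtained from them be?

The classical theory of identification is local. Under regularity conditions, the optimal active set can be recognized from any point close enough to a solution \cite{BM,FFK,OW}. Curtis, Robinson, and Zebiane \cite{CRZ} extend this theory to noisy function and derivative values. The noise that they can tolerate shrinks with the smallest inactive slack, the smallest active multiplier, and the conditioning of the active constraints. They ask whether methods that alternate between estimating an active set and computing a step on it can be given convergence guarantees under noise. Bounds on the time to identification, such as those in \cite{DILY}, also depend on margins and regularity constants.

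Much less is known without such constants. For a general convex objective one can enumerate faces \cite{NS}, or apply the randomized methods for abstract optimization problems, which take a subexponential number of steps \cite{Gartner,MSW}. In the abstract model of unique sink orientations, where a subproblem reveals only signs, a superpolynomial number of queries is necessary \cite{BDM}. Strongly polynomial bounds are known for special objectives, including a class of separable convex flow problems given suitable subproblem oracles \cite{Vegh} and, by the recent work of OpenAI, linear programs (see \cite{LTF}).

The contribution of this paper is a polynomial bound for general convex objectives with linear constraints. To our knowledge it is the first. Suppose that the nonzero slacks of one solution lie in $[\delta,1/\delta]$. We prove the following.
\begin{itemize}
\item An exact solution is found with $O(n^4\log m\,(\log m+\log\log(1/\delta)))$ equality-constrained subproblems (Theorem~\ref{th.exact}).
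\item The reduction can be carried out in time polynomial in $m$ and $\log\log(1/\delta)$, at the price of a larger polynomial number of subproblems (Theorem~\ref{th.poly}).
\item The active set of a solution, including its weakly active constraints, is identified within the first bound from multipliers alone, even if each has relative error $10^{-5}n^{-1}m^{-3/2}$ (Theorem~\ref{th.noisy}).
\end{itemize}

The objective enters these bounds only through $\delta$. It may be nonsmooth and arbitrarily ill conditioned, and the optimal multipliers may be tiny, zero, or nonunique. Moreover, $\log\log(1/\delta)$ is the number of bits in the floating-point \emph{exponent} of a slack. The bounds therefore stay polynomial when slacks are doubly exponentially small. Our subproblems are more general than those of a textbook active-set method: besides a working set, they may impose auxiliary linear equations.

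Several ingredients come from earlier work. We search a finite set by centerpoints, as in \cite{BO}, and a related elimination argument is used for max-norm contractions in \cite{CLY}. Our finite set is small for the same reason that the Hilbert geometry of a polytope has polynomial volume growth \cite{Vernicos}. Our local procedure is a shallow-cut ellipsoid method \cite{GLS} that treats thin directions separately, as is done for a different purpose in \cite{LPV}. The polynomial-time version uses parametric search \cite{Megiddo} and a max-norm search in logarithmic coordinates, a device from the strongly polynomial algorithm for linear programming (see \cite{Fearnley,LTF}). The step that removes all dependence on the objective is Lemma~\ref{lem.safe}. It shows that thin directions can be left free in a subproblem without ever producing a value below the constrained optimum.

\subsection{Notation}

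We write $[m]:=\{1,\dots,m\}$ and let $\ones$ denote a vector of ones. Inequalities between vectors are componentwise, as is the power $2^p$ of an integer vector $p$. Subscripts select components of vectors and rows of matrices. All constants in $O(\cdot)$ are absolute.

\subsection{Organization}

In \S\ref{sec.prelim}, we state the problem, the noise model, and two tools. In \S\ref{sec.box}, we analyze the local procedure on which all of our results rest. Exact subproblem solutions are treated in \S\ref{sec.exact} and noisy ones in \S\ref{sec.noisy}. We conclude in \S\ref{sec.conclusion}.

\section{Preliminaries}\label{sec.prelim}

Given $A\in\R^{m\times n}$ and $b\in\R^m$ with $m\ge2$, consider
\begin{equation}\label{eq.opt}
\min_{x\in\R^n}\ f(x)\quad\text{s.t.}\quad s(x):=b-Ax\ge0.
\end{equation}
Let $P$ be the feasible set, let $f_*$ be the optimal value, and let $\Acal(x):=\{i:s_i(x)=0\}$. The data $(A,b)$ are known, whereas $f$ is accessed only through subproblems. The following is assumed throughout.

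\begin{assumption}
The function $f:\R^n\to\R$ is convex and attains its infimum on every affine subspace on which it is bounded below. Problem \eqref{eq.opt} has a solution, and $A$ has rank $n$.
\end{assumption}

Attainment holds, for example, if $f$ is coercive, quadratic, or piecewise linear. The rank condition loses no generality. Without it, one leaves the directions in $\ker A$ free in every subproblem and replaces $n$ by the rank of $A$.

For $\delta\in(0,\frac14]$, define the compact set
\[
P_\delta:=\{x\in P: s_i(x)\in\{0\}\cup[\delta,1/\delta]\ \text{for all } i\in[m]\}
\]
and let $f_\delta$ be the minimum of $f$ over it. Call $\delta$ \emph{valid} if $P_\delta$ contains a solution of \eqref{eq.opt}. Every sufficiently small $\delta$ is valid.

For a working set $Z\subseteq[m]$, let $\Gcal_Z:=\{x\in\R^n:s_Z(x)=0\}$. A \emph{subproblem} is a feasible problem of the form
\begin{equation}\label{eq.sub}
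\min_x\ f(x)\quad\text{s.t.}\quad x\in\Gcal_Z\ \text{ and }\ Bx=c.
\end{equation}
It has no inequality constraints. If it is bounded below, then it has a solution, an optimal value $v$, and a multiplier vector $\lambda$ such that
\begin{equation}\label{eq.mult}
f(x)\ge v+\lambda^T(Bx-c)\quad\text{for all }x\in\Gcal_Z;
\end{equation}
see \cite[Theorem 28.2]{Rock}. In the \emph{exact} setting, one receives a solution, $v$, and $\lambda$. In the \emph{noisy} setting, one receives only a vector $\tilde\lambda$ with
\begin{equation}\label{eq.noise}
\|\tilde\lambda-\lambda\|_2\le\eta\|\lambda\|_2
\end{equation}
for a known $\eta\in[0,\frac12]$. In the exact setting we put $\eta=0$ and $\tilde\lambda=\lambda$. Note that \eqref{eq.noise} implies $\|\tilde\lambda-\lambda\|_2\le2\eta\|\tilde\lambda\|_2$.

We need two tools. The first is the shallow-cut step of the ellipsoid method.

\begin{lemma}\label{lem.ell}
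Let $E$ be a $k$-dimensional ellipsoid, and let $\ell$ be an affine function that is nonconstant on $E$ and vanishes at its center. Then $\{x\in E:\ell(x)\le\frac1{4k}\max_E\ell\}$ lies in an explicit ellipsoid of volume at most $e^{-1/(14k)}\operatorname{vol}E$.
\end{lemma}
\begin{proof}
We may take $E$ to be the unit ball and $\ell(x)=x_1$. The set lies in the ellipsoid
\[
\|x\|_2^2+\tfrac1{2k}(x_1+1)(x_1-\tfrac1{4k})\le1.
\]
Completing the square bounds the volume ratio by $(1+\frac3{16k^2})^{k/2}(1+\frac1{2k})^{-1/2}$. The logarithm of this number is at most $\frac3{32k}-\frac1{6k}\le-\frac1{14k}$.
\end{proof}

The second tool is used only in \S\ref{sec.poly}. It is due to OpenAI, builds on \cite{SF}, and is stated here as in Fearnley's exposition.

\begin{theorem}[{\cite[Theorem 3.9]{Fearnley}}]\label{th.hidden}
Let $h$ be an unknown point with even coordinates in a $k$-dimensional integer grid of width $M$. Suppose that an oracle returns one sign per coordinate at each grid point $p$. Suppose that at $p\ne h$ the $i$th sign is that of $h_i-p_i$ whenever $|h_i-p_i|=\|h-p\|_\infty$, and that all signs at $h$ are positive. Then a deterministic algorithm finds $h$ with a number of queries and bit operations polynomial in $k$ and $\log M$.
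\end{theorem}

\section{Minimization over a Box of Slacks}\label{sec.box}

This section gives a procedure that matches the exact minimum of $f$ over a box of slacks by a point in a slightly larger box. Its cost does not depend on $f$.

The input consists of a working set $Z$ with complement $I:=[m]\setminus Z$, bounds $l\le u$ in $\R^I$, and a \emph{margin} $w\in\R^I$ with $w>0$. Let $R\ge1$ satisfy $u-l\le Rw$. Define
\[
D(\theta):=\{x\in\Gcal_Z: l-\theta w\le s_I(x)\le u+\theta w\}\quad\text{and}\quad D:=D(0).
\]
Let $T:=\ker A_Z$ and $k:=\dim T$. Since $A$ has rank $n$,
\[
\|d\|:=\Big(\sum_{i\in I}(A_id/w_i)^2\Big)^{1/2}
\]
is a Euclidean norm on $T$. Lengths and orthogonality in this section refer to it. A point of $\Gcal_Z$ within distance $\theta'$ of $D(\theta)$ lies in $D(\theta+\theta')$. Set
\[
\Delta:=(R+2)\sqrt m,\qquad \rho:=\frac1{12\Delta},\qquad \tau:=\frac{\rho}{8n},
\]
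and observe that $D(1)$ has diameter at most $\Delta$. Throughout this section, assume that $\eta\le\tau/(2\Delta)$.

The procedure ends in one of two ways, which we call \emph{regular} and \emph{terminal}.

\begin{algorithm}\label{alg.box}
If $D=\emptyset$, stop (regular). If $k=0$, solve the subproblem on the single point $F=\{a\}=\Gcal_Z$ and stop (terminal). Otherwise, let $E$ be the ball in $\Gcal_Z$ of radius $\Delta$ about a point of $D$, let $\Lcal:=\emptyset$, and repeat the following.
\begin{enumerate}
\item If $D':=\{x\in D:\ell(x)\le\tau\text{ for all }\ell\in\Lcal\}$ is empty, stop (regular).
\item Let $a$ be the center of $E$. If $a\notin D(\frac12)$, use a violated bound to choose $\ell(x):=\pm(s_i(x)-s_i(a))$ that is negative on $D(\frac12)$, and go to Step 5.
\item Let $W$ be the span of the principal axes of $E$ with semilength at most $\rho$. Solve \eqref{eq.sub} on
\[
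F:=a+W=\{x\in\Gcal_Z:B(x-a)=0\},
\]
where $Bd$ lists the coordinates of $d\in T$ along the unit vectors of the remaining axes.
\item If $\tilde\lambda=0$ or $B$ has no rows, stop (terminal). Otherwise, add $\ell(x):=\tilde\lambda^TB(x-a)/\|\tilde\lambda\|_2$ to $\Lcal$.
\item Replace $E$ by the ellipsoid that Lemma~\ref{lem.ell} gives for $\ell$.
\end{enumerate}
\end{algorithm}

The gradient of the function $\ell$ in Step 4 is a unit vector orthogonal to $W$. Hence $\max_E\ell\ge\rho\ge8k\tau$, and the algorithm maintains the invariant
\begin{equation}\label{eq.inv}
\{x\in D(\tfrac12):\ell(x)\le2\tau\text{ for all }\ell\in\Lcal\}\subseteq E.
\end{equation}
Let $F_j$, $a_j$, $v_j$, and $\ell_j$ belong to the $j$th subproblem. Whenever $\ell_j$ is defined, \eqref{eq.mult} and \eqref{eq.noise} give
\begin{equation}\label{eq.cut}
x\in\Gcal_Z\ \text{ and }\ f(x)\le v_j\quad\Longrightarrow\quad \ell_j(x)\le2\eta\|x-a_j\|.
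\end{equation}

The subproblems ignore the box, so their solutions may lie far outside it. The next lemma shows that this cannot happen for a solution that is the best one so far.

\begin{lemma}\label{lem.safe}
If $x\in F_j$ and $f(x)\le v_i$ for all $i<j$, then $\|x-a_j\|\le\frac12$. In particular, every subproblem is bounded below.
\end{lemma}
\begin{proof}
The case $k=0$ is trivial. By induction, the earlier subproblems are bounded below, so \eqref{eq.cut} applies to them. Consider $E$, $W$, and $D'$ at the time that subproblem $j$ is posed. By Step 1, there is a point $y\in D'$. Let
\[
r:=\|x-a_j\|,\qquad \theta:=\frac1{2(r+\Delta)},\qquad z:=(1-\theta)y+\theta x.
\]
The points $y,a_1,\dots,a_j$ lie in $D(1)$, so each is within $r+\Delta$ of $x$. Thus $\|z-y\|\le\frac12$, and $z\in D(\frac12)$. For $i<j$, \eqref{eq.cut} gives
\[
\ell_i(z)\le\tau+2\eta\theta(r+\Delta)=\tau+\eta\le2\tau.
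\]
By \eqref{eq.inv}, both $y$ and $z$ lie in $E$. The orthogonal projections of $y-a_j$ and $z-a_j$ onto $W$ therefore have norm at most $\rho$. Since
\[
\theta(x-a_j)=(z-a_j)-(1-\theta)(y-a_j)
\]
lies in $W$, it follows that $\theta r\le2\rho$. This says that $r\le r/(3\Delta)+\frac13$, and $\Delta\ge3$ gives $r\le\frac12$.

Finally, $f$ is bounded below on the part of $F_j$ within distance $\frac12$ of $a_j$, and it exceeds $\min_{i<j}v_i$ at every other point of $F_j$.
\end{proof}

Let $y$ denote a solution of a subproblem whose optimal value is least among those posed in the run. In the exact setting, Algorithm~\ref{alg.box} returns such a point. In the noisy setting, $y$ appears only in the analysis.

\begin{lemma}\label{lem.box}
Suppose that $D\neq\emptyset$. Then the following hold.
\begin{enumerate}
\item[(a)] Algorithm~\ref{alg.box} stops after $O(n^2\log(mR))$ iterations.
\item[(b)] At a terminal stop, every minimizer of $f$ on the last set $F$ minimizes $f$ on $\Gcal_Z$ and lies within distance $\frac12$ of the last center $a\in D(\frac12)$.
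\item[(c)] At either kind of stop, $y\in D(1)$ and $f(y)\le\min_Df$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $k\ge1$. While $D'$ is nonempty, \eqref{eq.inv} shows that $E$ contains a ball of radius $\tau$. By Lemma~\ref{lem.ell}, there are at most $14k^2\ln(\Delta/\tau)+2$ iterations. Since $k\le n\le m$, this proves (a).

At a terminal stop one has $\lambda=0$, so by \eqref{eq.mult} the last optimal value is the minimum of $f$ on $\Gcal_Z$. It is therefore no larger than any earlier value, and (b) follows from Lemma~\ref{lem.safe}.

For (c), note that at least one subproblem is posed because $D\ne\emptyset$. Lemma~\ref{lem.safe} places $y$ within $\frac12$ of a point of $D(\frac12)$, so $y\in D(1)$. At a terminal stop, the bound on $f(y)$ follows from (b). At a regular stop, a point $x\in D$ with $f(x)\le f(y)$ would satisfy $\ell_j(x)\le2\eta\Delta\le\tau$ for all $j$ by \eqref{eq.cut}. This contradicts $D'=\emptyset$.
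\end{proof}

We now turn the procedure into a cut that is valid on all of $P$. For $d\in P$, define the neighborhood
\[
N(d):=\{x\in\R^n:\tfrac12s(d)\le s(x)\le\tfrac32s(d)\}.
\]
All of its points are feasible and have active set $\Acal(d)$. The defining inequalities are jointly linear in $(x,d)$. Consequently, for every convex set $C$,
\begin{equation}\label{eq.thick}
C^+:=\{d\in P:N(d)\cap C\ne\emptyset\}\quad\text{is convex.}
\end{equation}

To \emph{probe} $d$ means to run Algorithm~\ref{alg.box} with $Z=\Acal(d)$, $D=N(d)$, $w=\frac18s_I(d)$, and $R=8$. In this case $D(1)\subseteq P$, $\Delta=10\sqrt m$, and $\tau=1/(960n\sqrt m)$. From now on, we require
\begin{equation}\label{eq.eta}
\eta\le10^{-5}n^{-1}m^{-3/2},
\end{equation}
which ensures that $50m\eta\le\tau$ and $\eta\le\tau/(2\Delta)$ in a probe. Let $G$ be the face $P\cap\Gcal_Z$. After a terminal stop, set $C_d:=P\setminus G$. After a regular stop, set
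\[
C_d:=(P\setminus G)\ \cup\ \Big\{x\in G:\ \ell_j(x)\le2\eta\sum_{i\in I}\frac{s_i(x)+s_i(a_j)}{w_i}\ \text{ for all }j\Big\}.
\]
The only information about $f$ used to form $C_d$ is the list of vectors $\tilde\lambda$.

\begin{lemma}\label{lem.probe}
A probe uses $O(n^2\log m)$ subproblems, and its point $y$ is feasible. The set $C_d$ is convex, is disjoint from $N(d)$, and contains every $x\in P$ with $f(x)<f(y)$. After a regular stop, it also contains every solution of \eqref{eq.opt}.
\end{lemma}
\begin{proof}
The first sentence follows from Lemma~\ref{lem.box}. The set $C_d\cap G$ is convex. If an interior point of a segment in $P$ lies in the face $G$, then so do both endpoints. Hence $C_d$ is convex.

After a terminal stop, $N(d)\subseteq G$ and $f\ge f(y)$ on $G$, which proves the claims. Consider a regular stop. For $x\in G$, the sum in the definition of $C_d$ is at least $\|x-a_j\|$. By \eqref{eq.cut}, $C_d$ contains every $x\in P$ with $f(x)\le f(y)$. This includes every solution, because $y$ is feasible. For $x\in N(d)$, the sum is at most $25m$. A point of $N(d)\cap C_d$ would thus have $\ell_j(x)\le50m\eta\le\tau$ for all $j$, contradicting $D'=\emptyset$.
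\end{proof}

\section{Exact Subproblem Solutions}\label{sec.exact}

\subsection{Solution through Centerpoints}\label{sec.center}

An ordinary cutting plane passes through the query point. A probe excludes the entire neighborhood $N(d)$, so it is enough to search a finite set whose neighborhoods cover $P_\delta$.

\begin{lemma}\label{lem.net}
If $P_\delta\ne\emptyset$, then there is a finite set $H_0\subseteq P$, depending only on $(A,b,\delta)$, such that $P_\delta\subseteq\bigcup_{h\in H_0}N(h)$ and $\log|H_0|=O(n\log(m\log(1/\delta)))$.
\end{lemma}
\begin{proof}
Let $J=O(\log(1/\delta))$ be an integer with $\delta(3/2)^J>1/\delta$. Classify the points of $P_\delta$ by the signs of the $q:=m(J+1)$ affine functions $s_i(x)-\delta(3/2)^j$, where $i\in[m]$ and $0\le j\le J$. Any $q$ affine functions on $\R^n$ have at most $\sum_{i\le n}2^i\binom qi\le(2q+1)^n$ sign patterns. Let $H_0$ contain one point from each class. Two points in the same class have the same zero slacks, and their other slacks agree to within a factor of $3/2$. Each therefore lies in the neighborhood of the other.
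\end{proof}

A \emph{centerpoint} of a nonempty finite set $H\subseteq\R^n$ is a point that lies in the convex hull of every subset with more than $\frac n{n+1}|H|$ elements. Any $n+1$ such subsets intersect, so a centerpoint exists by Helly's theorem.

\begin{algorithm}\label{alg.global}
Set $H:=H_0$. While $H\ne\emptyset$, probe a centerpoint $d$ of $H$ and replace $H$ by $H\cap C_d^+$.
\end{algorithm}

\begin{lemma}\label{lem.count}
In both the exact and the noisy setting, the number of subproblems posed by Algorithm~\ref{alg.global} is
\begin{equation}\label{eq.bound}
O\big(n^4\log m\,(\log m+\log\log(1/\delta))\big).
\end{equation}
For every $\bar x\in P_\delta$, some probe has $\bar x\notin C_d$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem.probe} and \eqref{eq.thick}, the set $C_d^+$ is convex and does not contain $d$. Hence $|H\cap C_d^+|\le\frac n{n+1}|H|$, and there are at most $1+(n+1)\ln|H_0|$ probes. Lemmas~\ref{lem.probe} and~\ref{lem.net} now give \eqref{eq.bound}. For the last claim, choose $h\in H_0$ with $\bar x\in N(h)$ and consider the probe that removes $h$.
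\end{proof}

\begin{theorem}\label{th.exact}
In the exact setting, suppose that $P_\delta\ne\emptyset$. Among the subproblems posed by Algorithm~\ref{alg.global}, whose number is bounded by \eqref{eq.bound}, a solution $y$ with least objective value is feasible and has $f(y)\le f_\delta$. In particular, if $\delta$ is valid, then $y$ solves \eqref{eq.opt}.
\end{theorem}
\begin{proof}
The best point of each probe is feasible. Let $\bar x$ minimize $f$ over $P_\delta$. Some probe has $\bar x\notin C_d$, and by Lemma~\ref{lem.probe} the best point of that probe has value at most $f(\bar x)$.
\end{proof}

If no valid $\delta$ is known, one can run the algorithm repeatedly, starting from $\log\log(1/\delta)$ of order $\log m$ and doubling this quantity each time. The best point found is then optimal within the bound \eqref{eq.bound} for every valid $\delta$. If some solution is a vertex of $P$, one can instead take $H_0$ to be the set of vertices. The bound becomes $O(n^4\log^2m)$, with no dependence on the data.

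Theorem~\ref{th.exact} also gives a global, doubly exponential rate that holds however small the optimal slacks are.

\begin{corollary}\label{cor.eps}
Let $x_0$ be strictly feasible, and scale the constraints so that $s(x_0)=\ones$. Suppose that a solution $x_*$ has $s(x_*)\le\Gamma\ones$ with $\Gamma\ge1$. For every $\epsilon\in(0,\frac14]$, a feasible point $y$ with $f(y)-f_*\le\epsilon(f(x_0)-f_*)$ is found with $O(n^4\log m\,(\log m+\log\log(\Gamma/\epsilon)))$ subproblems.
\end{corollary}
\begin{proof}
The point $(1-\epsilon)x_*+\epsilon x_0$ lies in $P_\delta$ for $\delta=\epsilon/\Gamma$. Apply Theorem~\ref{th.exact} and convexity.
\end{proof}

\begin{remark}
These results depend on solving subproblems. With evaluations of $f$ and a subgradient only, accuracy $\epsilon$ requires $\Omega(\log(1/\epsilon))$ evaluations even in one variable \cite{NY}, and identification admits no bound in terms of $(n,m,\delta)$ at all. To see the latter, let $P=[0,1]\times[-1,2]$ and fix a deterministic method and a number of evaluations. By the univariate lower bound, there is a convex $\phi$, with minimizers only in $[0,1]$, such that the method evaluates no minimizer when applied to $\phi(x_2)$. For small $\epsilon>0$, the functions $\max\{\phi(x_2),\ \min\phi+\epsilon|x_1-\beta|\}$ with $\beta\in\{0,1\}$ both agree with $\phi(x_2)$ near all evaluated points. Their optimal active sets differ, although $\delta=\frac14$ is valid for both.
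\end{remark}

\subsection{Solution in Polynomial Time}\label{sec.poly}

Algorithm~\ref{alg.global} poses few subproblems, but it maintains an exponentially large set. We now remove this defect. An \emph{operation} is a real arithmetic operation, a comparison, a square root, or a symmetric eigendecomposition of order at most $n$. Linear programs can be solved in polynomially many operations \cite[Theorem 1]{LTF}, so Algorithm~\ref{alg.box} takes a number of operations polynomial in $m$ and $\log R$. We store the answers to subproblems, so that a repeated subproblem receives the same answer. In this subsection, \emph{polynomial} means polynomial in $m$ and $\log\log(1/\delta)$.

First, append the constraints $s_i(x)\le2/\delta$ and then replace $\delta$ by $\delta/4$. The new set $P_\delta$ contains the old one, and the new feasible set is contained in the old one. With $m$ now denoting the new number of constraints, we may therefore assume that
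\begin{equation}\label{eq.bounded}
s(x)\ge-\ones\quad\Longrightarrow\quad s(x)+\ones\le\delta^{-1}\ones.
\end{equation}
Define the constants
\[
L:=32m,\qquad \Lambda:=5mL^2,\qquad \epsilon:=\frac1{512m^2},\qquad \gamma:=\frac{\delta}{8mL\Lambda}.
\]

Fix a threshold $t\in\R\cup\{+\infty\}$ and a working set $Z$ with nonempty complement $I$. Put
\[
\sigma(x):=s_I(x)+\gamma\ones,\qquad U:=\{x\in\Gcal_Z:f(x)<t\},\qquad K:=\{x\in U:\sigma(x)\ge0\}.
\]
We specify boxes in $\Gcal_Z$ by bounds on $\sigma$. To \emph{test} a box means to run Algorithm~\ref{alg.box} on it. The test \emph{succeeds} if it returns a point $y$ with $f(y)<t$. By Lemma~\ref{lem.box}, a test succeeds whenever the box meets $U$, and a successful test returns a point of $U$ that violates the bounds by at most the margin. Every test below has $R=O(m^3)$.

For the analysis, suppose that
\begin{equation}\label{eq.hyp}
\text{there is a point }\bar x\in P_\delta\text{ with }f(\bar x)<t\text{ and }Z\subseteq\Acal(\bar x).
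\end{equation}
Then $\bar x\in K$, and $\sup_K\sigma_i\in[\gamma,1/\delta]$ by \eqref{eq.bounded}. Let $h_i$ be the least even integer with $2^{h_i}\ge\sup_K\sigma_i$. The vector $h$ lies in a known grid of width $M=O(\log(m/\delta))$. For each $i\in I$, some point of $K$ has $\sigma_i\ge2^{h_i}/4$. The average $\hat x\in K$ of these points satisfies
\begin{equation}\label{eq.hat}
\frac{2^h}{4m}\le\sigma(\hat x)\le2^h.
\end{equation}
Moreover, for every $c\ge0$,
\begin{equation}\label{eq.mix}
y\in U\ \text{ and }\ \sigma(y)\ge-c\,2^h\quad\Longrightarrow\quad\sigma(y)\le(1+4mc)\,2^h,
\end{equation}
because $(y+4mc\,\hat x)/(1+4mc)$ lies in $K$.

The next lemma provides the oracle for Theorem~\ref{th.hidden}. Call a grid point $p$ \emph{good} if $2^{\|h-p\|_\infty}\le L$.

\begin{lemma}\label{lem.sign}
At any grid point $p$, one can compute signs with $O(m+\log M)$ tests so that the following holds. If \eqref{eq.hyp} holds and $p$ is not good, then the $i$th sign is that of $h_i-p_i$ whenever $|h_i-p_i|=\|h-p\|_\infty$.
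\end{lemma}
\begin{proof}
Let $\omega:=2^p$ and $\kappa:=2^{\|h-p\|_\infty}\le2^M$. Let $S(\alpha)$ be the box $-\epsilon\alpha\omega\le\sigma\le\alpha\omega$. Testing these boxes with margin $\epsilon\alpha\omega$, use bisection to find $\alpha\in\{1,2,4,\dots,2^M\}$ such that the test of $S(\alpha)$ succeeds and either $\alpha=1$ or the test of $S(\alpha/2)$ fails. If the test of $S(2^M)$ fails, return positive signs instead.

Under \eqref{eq.hyp}, $\hat x\in S(\alpha')$ for all $\alpha'\ge\kappa$, so the bisection yields $\alpha\le\kappa$. It also yields a point $y_0\in U$ with $-2\epsilon\alpha\omega\le\sigma(y_0)\le2\alpha\omega$. For each $i\in I$, now test
\[
S(3\alpha)\cap\{\sigma_i\ge\alpha\omega_i/(8m)\}
\]
with margin $\epsilon\alpha\omega$. Make the $i$th sign positive if and only if this test succeeds.

Suppose that $2^{h_i}=\kappa\omega_i$. The point $z:=(1-\alpha/\kappa)y_0+(\alpha/\kappa)\hat x$ lies in $U\cap S(3\alpha)$. By \eqref{eq.hat},
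\[
\sigma_i(z)\ge\Big(\frac1{4m}-2\epsilon\Big)\alpha\omega_i\ge\frac{\alpha\omega_i}{8m}.
\]
Hence the test succeeds, as required.

Suppose instead that $\omega_i=\kappa2^{h_i}$ and that the test succeeds. It returns $y\in U$ with
\[
\sigma(y)\ge-4\epsilon\alpha\kappa\,2^h\quad\text{and}\quad\sigma_i(y)\ge\frac{\alpha\kappa}{16m}\,2^{h_i}.
\]
By \eqref{eq.mix}, $\alpha\kappa/(16m)\le1+16m\epsilon\alpha\kappa=1+\alpha\kappa/(32m)$. Thus $\kappa\le\alpha\kappa\le L$, so $p$ is good. If $p$ is not good, the sign is therefore negative.
\end{proof}

\begin{lemma}\label{lem.decide}
There is a deterministic polynomial-time procedure $\mathrm{Search}(t)$ that either returns a feasible point with objective value less than $t$ or fails. It does not fail if $f_\delta<t$. It accesses $t$ only through comparisons of the form $f(y)<t$, and any point that it returns has passed such a comparison.
\end{lemma}
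\begin{proof}
Start with $Z=\emptyset$ and proceed in rounds. If $Z=[m]$, test the set $\Gcal_Z$, which has at most one point, and return that point or fail accordingly. Otherwise, run the algorithm of Theorem~\ref{th.hidden} with the signs of Lemma~\ref{lem.sign}, stopping it at its time bound. Collect all grid points that it queries or outputs. For each such point $p$, put $\omega:=2^p$ and do the following.
\begin{enumerate}
\item[(i)] Test the box $\omega/(4mL)\le\sigma\le L\omega$ with margin $\omega/(8mL)$. If the test fails, skip $p$. Otherwise it yields a point $y_1$; return $y_1$ if it is feasible.
\item[(ii)] For each $i\in I$, test the box $\{0\le\sigma\le\Lambda\omega,\ \sigma_i=\Lambda\omega_i\}$ with margin $\omega$. If all of these tests fail, mark every $i\in I$ with $\Lambda\omega_i\le\delta$.
\end{enumerate}
If no index is marked during the round, fail. Otherwise, add the marked indices to $Z$ and begin a new round. There are at most $m+1$ rounds, and each takes polynomial time, with $2^p$ computed by repeated squaring.

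Now let $\bar x\in P_\delta$ have $f(\bar x)<t$. We first show that \eqref{eq.hyp} is preserved. Suppose that $p$ causes an index to be marked. Then $0\le\sigma(y_1)\le2L\omega<\Lambda\omega$, so the segment from $y_1$ to $\bar x$ lies in $K$. If some $\sigma_i$ reached $\Lambda\omega_i$ along this segment, the first such point would make one of the tests in (ii) succeed. Hence $\sigma(\bar x)<\Lambda\omega$. Every marked index thus has $s_i(\bar x)<\delta$, and so $s_i(\bar x)=0$.

It remains to show that no round fails. This is clear if $Z=[m]$. Otherwise, some collected point is good. Indeed, if no queried point is good, then all answers agree with an oracle that satisfies the hypotheses of Theorem~\ref{th.hidden}, and the output is $h$ itself.

Consider a good point $p$, so that $2^h/L\le\omega\le L2^h$. The box in (i) contains $\hat x$, so that test succeeds. A successful test in (ii) would give $y\in U$ with $\sigma(y)\ge-L2^h$ and $\sigma_i(y)\ge(\Lambda-1)2^{h_i}/L$. By \eqref{eq.mix}, this would force $\Lambda\le1+L+4mL^2$, which is false. All tests in (ii) therefore fail. Consequently, either an index is marked or $\omega>(\delta/\Lambda)\ones=8mL\gamma\ones$. In the latter case $\sigma(y_1)\ge\omega/(8mL)>\gamma\ones$, so $y_1$ is feasible and is returned.
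\end{proof}

The threshold $f_\delta$ is unknown, and bisection on it would not terminate. Parametric search avoids this.

\begin{theorem}\label{th.poly}
In the exact setting, suppose that $P_\delta\ne\emptyset$. A deterministic algorithm finds a feasible point $y$ with $f(y)\le f_\delta$, using numbers of subproblems and operations that are polynomial in $m$ and $\log\log(1/\delta)$. If $\delta$ is valid, then $y$ solves \eqref{eq.opt}.
\end{theorem}
\begin{proof}
Set $t_-:=-\infty$ and $t_+:=+\infty$. Simulate $\mathrm{Search}(t)$ with $t$ left unspecified, answering each question ``is $v<t$?'' as follows. If $v\le t_-$, answer yes. If $v\ge t_+$, answer no. Otherwise, execute $\mathrm{Search}(v)$. If it fails, set $t_-:=v$ and answer yes. If it returns a point, set $t_+:=v$ and answer no.

By Lemma~\ref{lem.decide}, at all times $t_-\le f_\delta$ and $\mathrm{Search}(t_+)$ does not fail. At all times one also has $t_-<t_+$, so every answer given so far is correct for $t=t_+$. The simulation thus respects the time bound of Lemma~\ref{lem.decide} and coincides with $\mathrm{Search}(t_+)$ for the final value of $t_+$. It therefore returns a feasible point $y$ for which the question ``is $f(y)<t$?'' was answered yes. Hence $f(y)\le t_-\le f_\delta$. The total cost is at most of the order of the square of the bound in Lemma~\ref{lem.decide}.
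\end{proof}

The accuracy in Corollary~\ref{cor.eps} can thus be attained in time polynomial in $m$ and $\log\log(\Gamma/\epsilon)$.

\section{Noisy Subproblem Solutions}\label{sec.noisy}

\subsection{Identification through Noisy Multipliers}

We return to the original constraints of \eqref{eq.opt} and suppose that each subproblem reveals only a vector $\tilde\lambda$ satisfying \eqref{eq.noise}. Algorithm~\ref{alg.global} can still be run, but its subproblems can no longer be ranked by their values. We compare them by further probes.

Each terminal probe produces a \emph{record} $(a,F)$, consisting of its last center and last affine subspace.

\begin{lemma}\label{lem.record}
If probing $d$ produces a record $(a,F)$, then $a\in P$ and $\Acal(a)=\Acal(d)$. Every minimizer of $f$ on $F$ lies in $N(a)$ and minimizes $f$ on $\Gcal_{\Acal(a)}$.
\end{lemma}
\begin{proof}
Since $a\in D(\frac12)$, one has $s_i(a)=0$ for $i\in\Acal(d)$ and $s_i(a)\ge\frac7{16}s_i(d)$ for all $i$. By Lemma~\ref{lem.box}(b), a minimizer $x$ on $F$ minimizes $f$ on $\Gcal_{\Acal(d)}$ and has $|s_i(x)-s_i(a)|\le\frac1{16}s_i(d)\le\frac12s_i(a)$ for all $i$.
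\end{proof}

\begin{algorithm}\label{alg.noisy}
Run Algorithm~\ref{alg.global} and list its records. While the list has at least two entries, choose two, say $(a,F)$ and $(a',F')$, and probe $d:=\frac12(a+a')$. If the probe is terminal, replace both entries by the new record. Otherwise, delete one of the two whose center lies outside $C_d^+$. Return the last remaining record.
\end{algorithm}

\begin{theorem}\label{th.noisy}
Suppose that $\delta$ is valid and that every multiplier estimate satisfies \eqref{eq.noise} with $\eta=10^{-5}n^{-1}m^{-3/2}$. Then Algorithm~\ref{alg.noisy} poses
\[
O\big(n^4\log m\,(\log m+\log\log(1/\delta))\big)
\]
subproblems and returns a record $(a,F)$. The function $f$ attains its minimum on $F$, and every minimizer solves \eqref{eq.opt} and has active set $\Acal(a)$. In particular, if \eqref{eq.opt} has a unique solution $x_*$, then $\Acal(a)=\Acal(x_*)$.
\end{theorem}
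\begin{proof}
By Lemmas~\ref{lem.safe} and~\ref{lem.record}, $f$ has minimizers on the set $F$ of any record $(a,F)$, and they are feasible with active set $\Acal(a)$. Call the record \emph{optimal} if they solve \eqref{eq.opt}. It suffices to show that the list always contains an optimal record and that it shrinks at each step.

Let $x_*\in P_\delta$ be a solution. By Lemma~\ref{lem.count}, some probe in Algorithm~\ref{alg.global} has $x_*\notin C_d$. By Lemma~\ref{lem.probe}, that probe is terminal, so $x_*\in\Gcal_{\Acal(d)}$. Its record is optimal by Lemma~\ref{lem.record}.

Now consider a probe at $d=\frac12(a+a')$. Suppose that it is terminal. Since $\Acal(d)=\Acal(a)\cap\Acal(a')$, the set $\Gcal_{\Acal(d)}$ contains $F$ and $F'$. The new record is thus optimal if either old one is.

Suppose that the probe is regular. The convex set $C_d^+$ does not contain $d$, so it omits $a$ or $a'$, and a deletion is possible. On the other hand, $C_d$ contains every solution. By Lemma~\ref{lem.record}, the center of an optimal record lies in $C_d^+$, so no optimal record is deleted.

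Each step shortens the list by one. The second phase therefore makes fewer probes than the first, and the bound follows as in Lemma~\ref{lem.count}.
\end{proof}

The tolerance \eqref{eq.eta} does not depend on $\delta$, on the multipliers of \eqref{eq.opt}, or on conditioning, and weakly active constraints are identified correctly. This does not conflict with the impossibility theorem of \cite{CRZ}, which concerns absolute errors in function and derivative values. Here the constraints are known, $\delta$ separates active from inactive slacks, and the error in a multiplier vector shrinks with the vector itself. When that vector is small, \eqref{eq.noise} may demand high absolute accuracy from the subproblem solver.

\subsection{Identification with Stochastic Errors}

Theorem~\ref{th.noisy} holds for every realization of the errors that satisfies \eqref{eq.noise}. The standard majority device of \cite{NY} extends it to estimates that are often arbitrarily wrong. If $f$ is differentiable, then each of our subproblems has a unique multiplier $\lambda$, because the rows of $B$ are linearly independent on $T$.

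\begin{corollary}
Let $f$ be differentiable, let $\delta$ and $\eta$ be as in Theorem~\ref{th.noisy}, and let $Q$ be the bound in that theorem. Suppose that, conditioned on the past, each call to the subproblem solver has relative error at most $\eta/3$ with probability at least $p>\frac12$. Then, for any $\beta\in(0,1)$, the conclusion of Theorem~\ref{th.noisy} can be obtained with probability at least $1-\beta$ using at most $rQ$ calls, where
\[
r:=\bigg\lceil\frac{\ln(Q/\beta)}{2(p-\frac12)^2}\bigg\rceil.
\]
\end{corollary}
\begin{proof}
Call the solver $r$ times for each subproblem, and stop after at most $Q$ subproblems. Among the $r$ estimates, select one that is the center of the smallest ball containing more than half of them. If more than half are within $\xi:=\eta\|\lambda\|_2/3$ of $\lambda$, then this ball has radius at most $2\xi$ and contains one of those estimates. The selected estimate is then within $3\xi$ of $\lambda$, so it satisfies \eqref{eq.noise}. By the Azuma--Hoeffding inequality, the conditional probability that at most half are within $\xi$ is at most $\exp(-2r(p-\frac12)^2)\le\beta/Q$. A union bound over the first subproblem at which this occurs completes the proof.
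\end{proof}

\section{Conclusion}\label{sec.conclusion}

We have shown that minimizing a convex function subject to linear inequalities reduces to a number of equality-constrained problems that is polynomial in the dimensions and in $\log\log(1/\delta)$. The reduction is global, needs none of the usual regularity conditions, and can be carried out in polynomial time. The optimal active set can also be identified with polynomially many subproblems from multipliers that carry a fixed relative error.

These are complexity results, and we do not claim that the algorithms are practical. Three questions remain open. First, we do not know whether the term $\log\log(1/\delta)$ can be removed, which would make the reduction strongly polynomial. Second, our polynomial bound on running time uses exact subproblem values, whereas the noisy result bounds only the number of subproblems. Third, our proofs use auxiliary linear equations, and we do not know whether subproblems defined by working sets alone suffice for general convex objectives.

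\end{document}
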